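\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\nt}{\noindent}
\newcommand{\bs}{\bigskip}
\newcommand{\mk}{\medskip}
\newcommand{\M}{{\mathbb M}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\Rt}{R\langle t\rangle}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\begin{document}

\begin{center}
{\Large\bf Sylvester Rank Functions and Unit-Regular Rings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\nt
A Sylvester rank function on a ring is called {\it regular\/} if it is
pulled back from a von Neumann regular ring. It has been asked whether
every Sylvester rank function on an algebra over a field is regular.
We answer this affirmatively in \S5, with a simple unit-regular ring as
the target. More generally, any such function with values in a partially
ordered abelian group $G$ with order-unit comes from a unit-regular
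algebra $S$, with $G$ order-embedded in $K_0(S)$. The proof, prepared in
\S\S3-4, applies a Schur complement argument resembling the one behind Khurana and Lam's
``Super Jacobson's Lemma'' to all matrices over a free extension of the
given algebra. In \S6, we deduce that a simple unit-regular ring need
not be strictly unperforated, even if it has a unique rank function.
Two open questions are recorded in \S7.
\end{abstract}

\nt
{\bf \S1. \ Introduction}

\bs
Building on Cohn's theory of matrix localization, Malcolmson [Ma] showed
in 1980 that the homomorphisms from a ring to division rings are described
by integer-valued rank functions on its matrices. Schofield [Sc] used
rational values to study homomorphisms to simple artinian rings, and real
values have since become a standard tool in the theory of $L^2$-Betti
numbers [Ja]. We shall allow the values to lie in any partially ordered
abelian group $G$.

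\bs\nt
{\bf Definition 1.1.} A {\it $G$-valued Sylvester rank function\/} (briefly,
a {\it rank function\/}) on a ring $R$ assigns to each rectangular matrix
$A$ over $R$ an element $\rho(A)\in G$, so that:

\mk\nt
(R1) $\rho(A)=0$ if $A$ is a zero matrix or an empty matrix;\\
(R2) $\rho(AB)\le\rho(A)$ and $\rho(AB)\le\rho(B)$;\\
(R3) $\rho\sm{A&C\\0&B}\ge\rho(A)+\rho(B)$, with equality if $C=0$.

\mk\nt
We call $\rho$ {\it real\/} if $G={\mathbb R}$ and $\rho(1)=1$. A real rank
function is {\it regular\/} if it has the form $\rk\circ\varphi$, where
$\varphi$ is a homomorphism from $R$ to a von Neumann regular ring $S$ and
$\rk$ is a real rank function on $S$.

\bs
The ring ${\mathbb Z}/4{\mathbb Z}$ has a real rank function that is not
regular (Example 2.3). For algebras over a field, however, Schofield proved
that every real rank function with values in $\frac1n{\mathbb Z}$ comes
from a simple artinian ring [Sc:~Theorem 7.12]. He also constructed
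homomorphisms from hereditary algebras to regular rings [Sc:~Ch.~6]. The
question whether {\it all\/} real rank functions on an algebra over a field
are regular is posed by Jaikin-Zapirain in [Ja:~\S5]; some special classes
of rings are treated in [JL]. Our first result settles this question.

\bs\nt
{\bf Theorem 1.2.} {\it Every real rank function $\rho$ on an algebra over
a field is regular. The ring $S$ can be taken simple and unit-regular, with
$\rk$ taking its values in the group generated by the values of $\rho$.}

\bs
This is the totally ordered case of the Embedding Theorem 5.3, which
realizes a $G$-valued rank function in a unit-regular ring without creating
any new inequalities in $G$. The partially ordered case settles a second
problem. For modules $P,Q$, write $nP$ for the direct sum of $n$ copies of
$P$, and write $P\lesssim Q$ (resp.~$P\prec Q$) if $P$ is isomorphic to a
direct summand (resp.~a proper direct summand) of $Q$. A regular ring is
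{\it strictly unperforated\/} if $nP\prec nQ$ implies $P\prec Q$ for its
finitely generated projective modules. Whether all simple unit-regular
rings have this property is a question going back to the work on
comparability by O'Meara [OM] and by Ara, Goodearl, Pardo and Tyukavkin
[AGPT]. Goodearl [Go$_2$] found unit-regular rings with torsion in $K_0$,
but torsion concerns modules of {\it equal\/} rank. Villadsen's examples
[Vi] of perforation in simple $C^*$-algebras are not regular rings.

\bs\nt
{\bf Theorem 1.3.} {\it For any field $k$ and any integer $N\ge2$, there is
a simple unit-regular $k$-algebra $S$ with a unique real rank function, an
idempotent $e\in S$, and an integer $m\ge1$, such that}
$$
mN\,(eS)\lesssim m\,((1-e)S),\qquad\mbox{\it but}\qquad
eS\not\lesssim(1-e)S.
$$
{\it In particular, $S$ is not strictly unperforated.}

\bs
We know of no earlier solution to either problem. Lemma 2.2 gives a rank form of the
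{\bf Super Jacobson's Lemma} of Khurana and Lam [KL:~(3.2)]: the element
$a+b-axb$ is a unit, is regular, or is unit-regular iff $a+b-bxa$ is.
(They credit the case of units to Menal and Moncasi [MM].) Their proof
exhibits the two elements as Schur complements in equivalent matrices, and
reads off their properties from those matrices. We use Schur complements to make
a definition. Every matrix over the free extension $\Rt$ is a Schur
complement in a matrix that is linear in $t$, and we {\it define\/} its
rank from the coefficients of that linear matrix.

\bs
After some preliminaries in \S2, we show in \S3 when such a definition is
independent of the linear matrix chosen. Two definitions of this kind are
given in \S4: one makes $t$ the inverse of a given element, and the other
makes $t$ generic. Iterating them proves the Embedding Theorem in \S5, and
Theorem 1.3 is derived from it in \S6.

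\bs
Throughout, $k$ is a field, algebras are unital $k$-algebras, and modules
are right modules. An {\it order-embedding\/} is a group homomorphism
$\iota$ such that $g\ge0$ iff $\iota(g)\ge0$. An element $u\ge0$ of $G$ is
an {\it order-unit\/} if each $g\in G$ is at most $nu$ for some $n\ge1$.
Standard facts on regular rings are taken from [Go$_1$]. In particular, a
regular ring is unit-regular iff it has stable range one, iff its finitely
generated projective modules cancel from direct sums of such modules
[Go$_1$:~(4.5), (4.12)].

\bs\nt
{\bf \S2. \ Basic Facts On Rank Functions}

\bs
Let $\rho$ be a $G$-valued rank function on $R$. We always write
$u=\rho(1)$.

\bs\nt
{\bf Lemma 2.1.} (1) {\it Ranks are $\ge0$. They are unchanged by adjoining
zero rows or columns, and by multiplication by invertible matrices.}\\
(2) {\it $\rho(A+B)\le\rho(A)+\rho(B)$, and deleting a row or a column
lowers the rank by at most $u$.}\\
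(3) {\it If $e=e^2$, $a\in eRe$ and $b\in(1-e)R(1-e)$, then
$\rho(a+b)=\rho(a)+\rho(b)$.}\\
(4) {\it The set $\ker\rho=\{a\in R:\rho(a)=0\}$ is an ideal, and $\rho$
induces a rank function on $R/\ker\rho$.}

\bs\nt
{\bf Proof.} (1) follows from (R1) and (R2). Each of $A+B$, $(A\;\,B)$ and
$\sm{A\\B}$ has the form $X\,{\rm diag}(A,B)\,Y$, and a single row or column
has rank $\le u$. This gives (2). For (3), use (2) and the equation
${\rm diag}(a,b)=\sm{e\\1-e}(a+b)\,(e\;\;\,1-e)$. Finally, (R2) and (2) show
that $\ker\rho$ is an ideal, that matrices over it have rank zero, and that
adding such a matrix changes no rank.\qed

\bs
The argument of [KL:~\S3] applies to ranks without change. It gives the
following identities, which are familiar for matrices over a field.

\bs\nt
{\bf Lemma 2.2.} {\it For any $a,b,x\in R$}:

\mk\nt
(1) {\it $\rho(a+b-axb)=\rho(a+b-bxa)$. In particular,
$\rho(1-ab)=\rho(1-ba)$.}\\
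(2) $\rho(a-axa)=\rho(a)+\rho(1-xa)-u$.

\bs\nt
{\bf Proof.} Elementary operations give the Schur complement formula
$\rho\sm{1&q\\p&r}=u+\rho(r-pq)$. Apply it to both sides of the equation
[KL:~(3.3)],
$$
\begin{pmatrix}1&-b\\1-ax&a\end{pmatrix}
\begin{pmatrix}1&0\\x&1\end{pmatrix}
=\begin{pmatrix}1-bx&-b\\1&a\end{pmatrix},
$$
after interchanging the rows on the right. This proves the first identity
in (1). The second follows on replacing $a,b,x$ by $1-a,\,1-b,\,1$. For (2),
start with ${\rm diag}(a,1-xa)$, add $x$ times the first row to the second,
and add the second column to the first. The result is $\sm{a&0\\1&1-xa}$,
which has rank $u+\rho(a-axa)$.\qed

\bs\nt
{\bf Example 2.3.} On $R={\mathbb Z}/4{\mathbb Z}$, let $\rho(A)$ be half the
length of the column space of $A$. Then $\rho(2)=1/2$. A regular ring has no
nonzero central nilpotent elements, so every homomorphism from $R$ to a
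regular ring kills $2$. This well known example shows that the ground field
cannot be omitted in Theorem 1.2.

\bs
We call $(R,G,\rho)$ a {\it ranked algebra\/} if $R$ is an algebra and $\rho$
is a $G$-valued rank function on it. An {\it extension\/} of it is a ranked
algebra $(R',G',\rho')$ with an algebra homomorphism $\varphi:R\to R'$ and an
order-embedding $\iota:G\to G'$ such that $\rho'\circ\varphi=\iota\circ\rho$.
We do not require $\varphi$ to be injective, so $R/\ker\rho$ is an extension
of $R$. Composites of extensions, and direct limits of chains of extensions,
are again extensions. We usually suppress $\varphi$ and $\iota$.

\bs\nt
{\bf \S3. \ The Linearization Lemma}

\bs
Let $\Rt$ be the free product of $R$ and $k[t]$ over $k$. If $\{r_i\}$ is a
$k$-basis of $R$, the words $r_{i_0}tr_{i_1}t\cdots tr_{i_j}$ $(j\ge0)$ form
a $k$-basis of $\Rt$. The description of matrices over $\Rt$ given below is
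the linearization technique of Higman and Cohn [Co], in the form used in the
realization theory of Kalman and Sch\"utzenberger (see [BR]).

\bs
A {\it system\/} is a block matrix $\Sigma=\sm{D&C\\B&A}$ over $R$ such that
$A$ is square and $At$ is nilpotent over $\Rt$. If $D$ is $p\times q$ and $A$
is $n\times n$, we say that $\Sigma$ has $q$ {\it inputs\/}, $p$
{\it outputs\/} and $n$ {\it states\/}. Any of these numbers may be zero.
Thus an input indexes a column, an output indexes a row, and a state indexes
one of each. The {\it transfer matrix\/} of $\Sigma$ is
$$
F_\Sigma=D+Ct\,(I-At)^{-1}B=D+\sum_{j\ge0}Ct\,(At)^jB,
$$
the Schur complement of $I-At$ in $\sm{D&-Ct\\B&I-At}$. It is unaffected by a
{\it change of state basis\/}, which replaces $(A,B,C)$ by
$(UAU^{-1},UB,CU^{-1})$ with $U\in{\rm GL}_n(k)$.

\bs
For systems of matching sizes, define $\Sigma_1\dotplus\Sigma_2$ and
$\Sigma_1*\Sigma_2$ to be, respectively,
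$$
\begin{pmatrix}D_1+D_2&C_1&C_2\\B_1&A_1&0\\B_2&0&A_2\end{pmatrix}
\quad\mbox{and}\quad
\begin{pmatrix}D_1D_2&C_1&D_1C_2\\B_1D_2&A_1&B_1C_2\\B_2&0&A_2\end{pmatrix}.
$$
Their transfer matrices are $F_{\Sigma_1}+F_{\Sigma_2}$ and
$F_{\Sigma_1}F_{\Sigma_2}$. A matrix over $R$ is the transfer matrix of a
system without states, and $t$ is that of $\sm{0&1\\1&0}$. Hence every matrix
over $\Rt$ is a transfer matrix. For later use, note that deleting the last
block row, or the middle block column, of $\Sigma_1*\Sigma_2$ leaves,
respectively,
$$
\begin{pmatrix}D_1&C_1\\B_1&A_1\end{pmatrix}
\begin{pmatrix}D_2&0&C_2\\0&I&0\end{pmatrix}
\quad\mbox{and}\quad
\begin{pmatrix}D_1&0\\B_1&0\\0&I\end{pmatrix}
\begin{pmatrix}D_2&C_2\\B_2&A_2\end{pmatrix}.
\leqno(3.1)
$$

Suppose that the inputs, the outputs and the states of $\Sigma$ are each
divided into a first and a second group. Each group then determines a
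submatrix $\Sigma_i$. We say that $\Sigma$ is {\it triangular with blocks\/}
$\Sigma_1,\Sigma_2$ if all entries lying in a row of the second group and a
column of the first group are zero. The blocks are then systems. If the other
off-diagonal part is also zero, $\Sigma$ is {\it diagonal\/}. A system is
{\it closed\/} if it has no inputs and no outputs.

\bs\nt
{\bf Linearization Lemma 3.2.} {\it Let $(R,G,\rho)$ be a ranked algebra, and
let $G\subseteq G'$ be an order-embedding. Suppose that $r$ is a function
from systems to $G'$ with the following properties.}

\mk\nt
(S1) {\it $r$ is invariant under changes of state basis, and
$r(\Sigma)=\rho(D)$ if $\Sigma$ has no states.}\\
(S2) {\it If $\Sigma$ is triangular, then
$r(\Sigma)\ge r(\Sigma_1)+r(\Sigma_2)$, with equality if $\Sigma$ is
diagonal.}\\
(S3) {\it If $\Sigma$ is triangular and one block is closed, then deleting
that block does not change $r$.}\\
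(S4) {\it $r(\Sigma_1*\Sigma_2)\le r(\Sigma_i)$ for $i=1,2$.}

\mk\nt
{\it Then $\rho'(F_\Sigma):=r(\Sigma)$ is a well-defined rank function on
$\Rt$ extending $\rho$.}

\bs\nt
{\bf Proof.} We first show that $r(\Sigma\dotplus\Sigma_0)=r(\Sigma)$
whenever $\Sigma_0=\sm{D&C\\B&A}$ has transfer matrix zero. Write
$A=\sum A_ir_i$, $B=\sum B_ir_i$ and $C=\sum C_ir_i$, with coefficient
matrices over $k$. Comparing coefficients of the basis words of $\Rt$ gives
$D=0$ and
$$
C_{i_0}A_{i_1}\cdots A_{i_j}B_{i_{j+1}}=0\qquad
\mbox{for all $j\ge0$ and all indices.}
$$
Let $V_0$ be the $k$-span of the columns of all the products
$A_{i_1}\cdots A_{i_j}B_{i_{j+1}}$. It contains the columns of each $B_i$, is
invariant under each $A_i$, and is killed by each $C_i$. In a state basis
beginning with a basis of $V_0$, we therefore have
$$
\Sigma_0=\begin{pmatrix}0&0&C''\\B'&A'&*\\0&0&A''\end{pmatrix}.
$$
Now $\Sigma\dotplus\Sigma_0$ is triangular with the closed second block
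$A''$. After this is deleted, what remains is triangular with the closed
first block $A'$ and the second block $\Sigma$. By (S1) and (S3), the claim
follows.

\mk
Suppose that $F_\Sigma=F_{\Sigma'}$, and choose $\Sigma^-$ with transfer
matrix $-F_\Sigma$. Both $\Sigma^-\dotplus\Sigma'$ and
$\Sigma\dotplus\Sigma^-$ have transfer matrix zero. Since states may be
permuted, the claim gives
$r(\Sigma)=r(\Sigma\dotplus\Sigma^-\dotplus\Sigma')=r(\Sigma')$. Thus $\rho'$
is well defined.

\mk
By (S1), $\rho'$ extends $\rho$ and so satisfies (R1). By (S4), it satisfies
(R2). For (R3), let $F_i$ be the transfer matrix of $\sm{D_i&C_i\\B_i&A_i}$
$(i=1,2,3)$. Then $\sm{F_1&F_3\\0&F_2}$ is the transfer matrix of a triangular
system which, with rows and columns listed by groups, is
$$
\left(\begin{array}{ccc|cc}
D_1&C_1&C_3&D_3&0\\ B_1&A_1&0&0&0\\ 0&0&A_3&B_3&0\\ \hline
0&0&0&D_2&C_2\\ 0&0&0&B_2&A_2\end{array}\right).
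$$
Its blocks have transfer matrices $F_1$ and $F_2$. If $F_3=0$, we may take
the third system to have no states, and the displayed system is then
diagonal. So (R3) follows from (S2).\qed

\bs\nt
{\bf \S4. \ Extensions of Rank Functions Via Schur Complements}

\bs
Fix a ranked algebra $(R,G,\rho)$. Our first application of Lemma 3.2 inverts
an element of full rank. For real rank functions, this is a case of
Schofield's theorem on universal localization ([Sc:~Theorem 7.4]; see also
[Li]).

\bs\nt
{\bf Inversion Theorem 4.1.} {\it If $v\in R$ and $\rho(v)=u$, then $v$
becomes a unit in an extension of $R$ with the same group $G$.}

\bs\nt
{\bf Proof.} For a system $\Sigma$ with $n$ states, put
$$
\Sigma(v)=\begin{pmatrix}D&C\\B&A-vI\end{pmatrix},\qquad
r(\Sigma)=\rho(\Sigma(v))-nu.
$$
Then (S1) is clear, and (S2) follows from (R3).

\mk
Next, $r\ge0$ on closed systems. Indeed, write $A=\sum A_ir_i$ as before.
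Since $At$ is nilpotent, all sufficiently long products of the $A_i$ vanish.
So $A$ is strictly upper triangular in some state basis, and (R3) gives
$\rho(A-vI)\ge n\rho(v)=nu$.

\mk
Let $\Sigma$ be triangular, where the block $\Sigma_i$ has $n_i$ states. If
$\Sigma_2$ is closed, then $r(\Sigma)\ge r(\Sigma_1)$ by (S2). Deleting the
$n_2$ columns of the second group from $\Sigma(v)$ leaves $\Sigma_1(v)$ and
some zero rows, so Lemma 2.1(2) gives the reverse inequality. If $\Sigma_1$
is closed, delete its $n_1$ rows instead. This proves (S3).

\mk
The factorizations (3.1) remain valid with $A_i-vI$ in place of $A_i$.
Hence $\rho((\Sigma_1*\Sigma_2)(v))$ is at most $\rho(\Sigma_1(v))+n_2u$ and
at most $\rho(\Sigma_2(v))+n_1u$. This is (S4), so we obtain a rank function
$\rho'$ on $\Rt$. Using systems with one state,
$$
\rho'(1-vt)=\rho\begin{pmatrix}1&-v\\1&-v\end{pmatrix}-u=0,\qquad
\rho'(1-tv)=\rho\begin{pmatrix}1&1\\-v&-v\end{pmatrix}-u=0.
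$$
Thus $t$ is the inverse of $v$ in $\Rt/\ker\rho'$.\qed

\bs
For a generic $t$, one expects the rank of $atb$ to be the smaller of
$\rho(a)$ and $\rho(b)$. These two may be incomparable, so we must adjoin
formal infima to $G$. The classical way to do this, due to Lorenzen [Lo],
produces a lattice-ordered group. There $ng\ge0$ implies $g\ge0$, which would
destroy the example we want in \S6. We avoid this by indexing the infima by
lattices and comparing them only through order-preserving maps.

\bs
Write $L(V)$ for the lattice of subspaces of a $k$-space $V$. A
{\it family\/} is an arbitrary function $\alpha:L\to G$, where $L$ is a
finite product of lattices $L(k^n)$. Given a second family $\beta:L'\to G$,
define $\alpha+\beta$ on $L\times L'$ by $(x,y)\mapsto\alpha(x)+\beta(y)$.
Write $\alpha\le\beta$ if there is an {\it order-preserving\/} map
$\mu:L'\to L$ such that
$$
\alpha(\mu(y))\le\beta(y)\qquad\mbox{for all $y\in L'$.}
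$$
This is a preorder compatible with addition. Identifying $\alpha$ with
$\beta$ when $\alpha\le\beta\le\alpha$, we obtain a partially ordered
commutative monoid of classes $[\alpha]$. The next proof is a finite form of
the Knaster--Tarski fixed point argument.

\bs\nt
{\bf Cancellation Lemma 4.2.} {\it If $\alpha+\gamma\le\beta+\gamma$, then
$\alpha\le\beta$.}

\bs\nt
{\bf Proof.} Let $L,L',L''$ be the domains of $\alpha,\beta,\gamma$, and let
$(\mu,\nu):L'\times L''\to L\times L''$ witness the given inequality. For
$y\in L'$, let $z_0(y)$ be the least element of $L''$, and put
$z_{j+1}(y)=\nu(y,z_j(y))$. By induction, each $z_j$ is order-preserving, and
$z_j(y)\le z_{j+1}(y)$. If $h$ is the height of $L''$, then $z:=z_h$ therefore
satisfies $\nu(y,z(y))=z(y)$ for all $y$. Hence
$$
\alpha(\mu(y,z(y)))+\gamma(z(y))\le\beta(y)+\gamma(z(y)).
$$
Cancelling in $G$, we see that $y\mapsto\mu(y,z(y))$ witnesses
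$\alpha\le\beta$.\qed

\bs
Consequently, the monoid of classes embeds in a partially ordered abelian
group $\widehat G$, in which $[\beta]-[\alpha]\ge0$ iff $\alpha\le\beta$. The
families on a one-point lattice give an order-embedding $G\to\widehat G$.
Taking constant maps for $\mu$, we see that $[\alpha]\ge g$ if all values of
$\alpha$ are $\ge g$, and that $[\alpha]=g$ if $\alpha$ has a least value $g$.

\bs
Now let $\Sigma$ be a system with $q$ inputs, $p$ outputs and $n$ states, and
put $V=k^n$. View $\Sigma$ as a map
$(k^q\oplus V)\otimes_kR\to(k^p\oplus V)\otimes_kR$. For $W\in L(V)$,
restriction and projection give a map
$$
\Sigma_W:\;(k^q\oplus W)\otimes_kR\longrightarrow(k^p\oplus V/W)\otimes_kR.
$$
Its rank $\rho(\Sigma_W)$ may be computed in any $k$-bases. The formula below
is in the spirit of the subspace formula for the noncommutative rank of a
linear matrix over a field [FR].

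\bs\nt
{\bf Generic Extension Theorem 4.3.} {\it The formula}
$$
\rho'(F_\Sigma)=\bigl[\,W\mapsto\rho(\Sigma_W)\,\bigr]
$$
{\it defines a $\widehat G$-valued rank function on $\Rt$ extending $\rho$.
If $a,b\in R$ have comparable ranks, then
$\rho'(atb)=\min\{\rho(a),\rho(b)\}$. If $G$ is totally ordered, then $\rho'$
takes its values in $G$.}

\bs\nt
{\bf Proof.} Let $r(\Sigma)$ be the right-hand side. Then $r\ge0$, and (S1)
is clear.

\mk
Let $\Sigma$ be triangular, with state space $V=V_1\oplus V_2$, and let
$\Sigma_i$ have $q_i$ inputs and $p_i$ outputs. For $W\in L(V)$, put
$W_1=W\cap V_1$, and let $W_2$ be the projection of $W$ to $V_2$. There are
exact sequences of $k$-spaces
\begin{gather*}
0\to k^{q_1}\oplus W_1\to k^q\oplus W\to k^{q_2}\oplus W_2\to0,\\
0\to k^{p_1}\oplus V_1/W_1\to k^p\oplus V/W\to k^{p_2}\oplus V_2/W_2\to0.
\end{gather*}
After tensoring with $R$, the map $\Sigma_W$ restricts to $(\Sigma_1)_{W_1}$
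on the left-hand terms, and induces $(\Sigma_2)_{W_2}$ on the right-hand
terms. So (R3) gives
$$
\rho((\Sigma_1)_{W_1})+\rho((\Sigma_2)_{W_2})\le\rho(\Sigma_W).
$$
As $W\mapsto(W_1,W_2)$ is order-preserving,
$r(\Sigma_1)+r(\Sigma_2)\le r(\Sigma)$. In the diagonal case, the map
$(W_1,W_2)\mapsto W_1\oplus W_2$ gives the reverse inequality. This proves
(S2).

\mk
For (S3) and (S4), we use the order-preserving maps $W_1\mapsto W_1\oplus0$,
$\,W_1\mapsto W_1\oplus V_2$, $\,W_2\mapsto0\oplus W_2$ and
$W_2\mapsto V_1\oplus W_2$. If $\Sigma_2$ is closed, then
$\Sigma_{W_1\oplus0}$ is $(\Sigma_1)_{W_1}$ with zero rows adjoined, so
$r(\Sigma)\le r(\Sigma_1)$. If $\Sigma_1$ is closed, then
$\Sigma_{V_1\oplus W_2}$ is $(\Sigma_2)_{W_2}$ with zero columns adjoined, so
$r(\Sigma)\le r(\Sigma_2)$. In both cases, (S2) and $r\ge0$ give equality,
proving (S3). By (3.1), $(\Sigma_1*\Sigma_2)_{W_1\oplus V_2}$ has
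$(\Sigma_1)_{W_1}$ as a left factor, and $(\Sigma_1*\Sigma_2)_{0\oplus W_2}$
has $(\Sigma_2)_{W_2}$ as a right factor. This proves (S4), so Lemma 3.2
applies.

\mk
The element $atb$ is the transfer matrix of $\sm{0&a\\b&0}$. The only
subspaces here are $0$ and $k$, and they give the values $\rho(b)$ and
$\rho(a)$. This proves the second assertion.

\mk
For the last assertion, we show that $\alpha(W):=\rho(\Sigma_W)$ has a least
value when $G$ is totally ordered. For $W,W'\in L(V)$, the diagonal maps
$$
W\cap W'\to W\oplus W',\qquad V/(W\cap W')\to V/W\oplus V/W'
$$
are injective. Taking differences identifies their cokernels with $W+W'$ and
$V/(W+W')$. Treating $k^q$ and $k^p$ in the same way, we bring
${\rm diag}(\Sigma_W,\Sigma_{W'})$ to block triangular form, with diagonal
blocks $\Sigma_{W\cap W'}$ and $\Sigma_{W+W'}$. Hence
$$
\alpha(W\cap W')+\alpha(W+W')\le\alpha(W)+\alpha(W').\leqno(4.4)
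$$
We prove by induction on $\dim V$ that any function satisfying (4.4) has a
least value. Call a set $X\subseteq L(V)$ {\it coinitial\/} if each value of
$\alpha$ is $\ge$ some value taken on $X$. Since $G$ is totally ordered, a
finite union of non-coinitial sets is not coinitial. So there is a largest
$d$ such that the subspaces of dimension $d$ form a coinitial set. If
$d=\dim V$, then $\alpha(V)$ is the least value. Otherwise, we can choose
$W'$ of dimension $d$ such that $\alpha(W')$ is smaller than all values on
subspaces of larger dimension. Then $\alpha(W+W')\ge\alpha(W')$ for every
$W$, and (4.4) gives $\alpha(W\cap W')\le\alpha(W)$. Thus $L(W')$ is
coinitial, and the inductive hypothesis applies to it.\qed

\bs\nt
{\bf \S5. \ The Embedding Theorem and Its Applications}

\bs
We now combine the two extensions of \S4. The rank function of any extension
will again be denoted by $\rho$.

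\bs\nt
{\bf Lemma 5.1.} {\it If $a,e\in R$ are such that $e=e^2$ and
$\rho(e)\le\rho(a)$, then $e=paq$ for some elements $p,q$ of an extension
of $R$.}

\bs\nt
{\bf Proof.} Applying Theorem 4.3 twice, we adjoin $t$ with
$\rho(ate)=\rho(e)$, and then $t'$ such that $c:=et'ate$ has rank $\rho(e)$.
By Lemma 2.1(3), the element $v=c+(1-e)$ has rank $u$. Theorem 4.1 makes $v$
a unit in a further extension. Since $ve=c$, we then have
$e=(v^{-1}et')\,a\,(te)$.\qed

\bs
If $e=pfq$ where $e,f$ are idempotents of a ring $S$, then $e':=fqepf$ is an
idempotent in $fSf$ with $e'S\cong eS$. Since $e=pe'q$, the idempotents $e$
and $e'$ have the same rank. We shall use this observation twice.

\bs\nt
{\bf Lemma 5.2.} {\it If $g\in G$ and $0\le g\le u$, then some extension of
$R$ contains an idempotent of rank $g$.}

\bs\nt
{\bf Proof.} Give $R\times k$ the rank function
$(A,M)\mapsto\rho(A)+{\rm rank}(M)\,g$. The idempotents $e=(0,1)$ and
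$f=(1,0)$ have ranks $g$ and $u$. By Lemma 5.1, $e=pfq$ in an extension $R'$
of $R\times k$. The corner $fR'f$, with the restricted rank function, is an
extension of $R$, and it contains the idempotent $fqepf$ of rank $g$.\qed

\bs
Both lemmas also apply to $\M_n(R)$, ranked by viewing its matrices as
matrices over $R$. An extension $R'$ of $\M_n(R)$ has the form $\M_n(R'')$,
where $R''=E_{11}R'E_{11}$ is an extension of $R$ and the $E_{ij}$ are the
matrix units. The rank function of $R'$ is the one induced from $R''$,
because a matrix $X$ over $R'$ and the block matrix $(E_{1i}XE_{j1})_{i,j}$
are two-sided multiples of each other. Note also that none of these
extensions enlarges a totally ordered group $G$.

\bs\nt
{\bf Embedding Theorem 5.3.} {\it Let $(R,G,\rho)$ be a ranked algebra such
that $u=\rho(1)$ is an order-unit of $G$. Then there are a unit-regular
algebra $S$, a homomorphism $\varphi:R\to S$, and an order-embedding
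$\iota:G\to K_0(S)$, such that}
$$
\iota(\rho(A))=[\,\varphi(A)\,S^{\,q}\,]
$$
{\it for every $p\times q$ matrix $A$ over $R$. If $G$ is totally ordered,
$\iota$ can be taken to be an isomorphism.}

\bs\nt
{\bf Proof.} Well-order all instances of the hypotheses of Lemmas 5.1 and 5.2
in all the algebras $\M_n(R)$. Carry out the corresponding extensions in
turn, taking direct limits at limit ordinals, and finally factor out the
kernel of the rank function. Repeat this whole process countably many times
and take the direct limit. We obtain an extension $(S,H,\rho)$ with
$\ker\rho=0$, such that for every $n$:

\mk\nt
(a) each $h\in H$ with $0\le h\le nu$ is the rank of an idempotent in
$\M_n(S)$;\\
(b) if $a,e\in\M_n(S)$, $e=e^2$ and $\rho(e)\le\rho(a)$, then $e=paq$ for some
$p,q\in\M_n(S)$.

\mk\nt
If $G$ is totally ordered, we have $H=G$.

\mk
Let $a\in S$. By (a) and (b), there is an idempotent $e=paq$ with
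$\rho(e)=\rho(a)$. Put $x=qp$. Lemma 2.2(1) gives
$$
\rho(1-xa)=\rho(1-q(pa))=\rho(1-paq)=u-\rho(a).
$$
By Lemma 2.2(2), $\rho(a-axa)=0$, so $a=axa$. Thus $S$ is regular.

\mk
Setting $\dim(eS^n)=\rho(e)$ for idempotents $e\in\M_n(S)$ defines an
additive function on isomorphism classes of finitely generated projective
$S$-modules. Suppose that two idempotents $e,f\in\M_n(S)$ have the same rank.
By (b), there is an idempotent $e'=fe'f$ with $e'S^n\cong eS^n$. Then
$\rho(f-e')=0$, so $f=e'$. Hence $\dim$ is injective on isomorphism classes.
In particular, these modules cancel from direct sums, and $S$ is
unit-regular.

\mk
By (a), $\dim$ now induces an isomorphism of ordered groups from $K_0(S)$
onto $\{h\in H:-nu\le h\le nu\mbox{ for some }n\}$. This subgroup contains
$G$, and we let $\iota$ be the restriction to $G$ of the inverse isomorphism.
Finally, any $p\times q$ matrix $A$ over $S$ satisfies $A=AXA$ for some $X$.
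The idempotent $AX$ has the same column space and the same rank as $A$, so
$\dim(AS^q)=\rho(A)$.\qed

\bs\nt
{\bf Proof of Theorem 1.2.} Let $G\subseteq{\mathbb R}$ be the group
generated by the values of $\rho$. The proof above yields a unit-regular
extension $S$ with a $G$-valued rank function $\rk$. If $0\ne a\in S$, then
$n\,\rk(a)\ge1$ for some $n$, so $S\lesssim n(aS)$ and $SaS=S$. Thus $S$ is
simple.\qed

\bs\nt
{\bf Remark 5.4.} If $G=\frac1n{\mathbb Z}$ and $u=1$, then $S\cong nP$ for
an indecomposable module $P$. As $S$ is regular, $P$ is simple, so
$S\cong\M_n(D)$ for a division ring $D$. This recovers the theorem of
Schofield quoted in \S1.

\bs
Taking $R=k$ and $\rho(A)={\rm rank}(A)\,u$ in Theorem 5.3, we obtain the
following.

\bs\nt
{\bf Corollary 5.5.} {\it For any partially ordered abelian group $G$ with an
order-unit $u$, there are a unit-regular $k$-algebra $S$ and an
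order-embedding $G\to K_0(S)$ sending $u$ to $[S]$.}

\bs\nt
{\bf \S6. \ Perforation in Simple Unit-Regular Rings}

\bs
The algebras in Corollary 5.5 need not be simple. To prove Theorem 1.3, we
first produce a suitable algebra with many finite-dimensional
representations, and then pass to a direct limit. The first step uses a
construction of Tyukavkin, as developed by Goodearl, Menal and Moncasi [GMM].
We include the proof, since we need it to preserve unit-regularity.

\bs
We shall use the following standard lifting facts for an ideal $J$ of a
regular ring $T$. Idempotents lift modulo $J$. For finitely generated
projective modules $P,Q$, any map $P/PJ\to Q/QJ$ lifts to a map $P\to Q$,
whose kernel and image are direct summands. If the given map is injective,
the kernel $K$ of the lift satisfies $K=KJ$. If it is surjective, the same
holds for the cokernel.

\bs\nt
{\bf Lemma 6.1.} {\it Every nonzero unit-regular algebra $S$ of countable
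dimension is a quotient of a unit-regular subalgebra $T$ of
$\prod_{d\ge1}\M_d(k)$.}

\bs\nt
{\bf Proof.} As in [GMM], embed $S$ in the algebra of row- and column-finite
${\mathbb N}\times{\mathbb N}$ matrices over $k$. (Let $S$ act on
$S^{({\mathbb N})}$ and on an invariant subspace of its dual that has
countable dimension and separates points. By Mackey's theorem, a
nondegenerate pairing of spaces of countable dimension admits dual bases.)

\mk
Pad finite matrices with zeros. Say that $(a_d)\in\prod\M_d(k)$
{\it converges\/} to $a\in S$ if, for each $i$, the $i$-th row and column of
$a_d$ agree with those of $a$ for all large $d$. The sequences converging to
elements of $S$ form a subalgebra $T$, and taking limits is a homomorphism
$T\to S$. It is onto, as truncation shows. Let $J$ be its kernel. For any
finite subset of $J$, there are integers $m_d\le d$ with $m_d\to\infty$ such
that the subset lies in the product of the lower right corners
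$\M_{d-m_d}(k)$. This product is a regular ring contained in $J$. So $J$ and
$T/J$ are regular, and hence so is $T$ [Go$_1$:~(1.3)].

\mk
Let $a=aba$ in $T$, and put $e=1-ba$, $f=1-ab$. To see that $a$ is
unit-regular, we must show that $eT\cong fT$. This holds modulo $J$, since
$S$ is unit-regular. By the lifting facts, $eT\cong P\oplus e'T$ and
$fT\cong P\oplus f'T$ for some module $P$ and idempotents $e',f'\in J$. In
every coordinate, $e$ and $f$ have the same rank, and hence so do $e'$ and
$f'$. Thus $e'$ and $f'$ are equivalent idempotents in a product of corners
as above, so $e'T\cong f'T$.\qed

\bs\nt
{\bf Proposition 6.2.} {\it There are a unit-regular subalgebra $T$ of
$\prod_d\M_d(k)$ and finitely generated projective $T$-modules
$Z_1,Z_2,\dots$ such that, for all $n,l\ge1$,}
$$
T\lesssim(n+1)Z_n,\qquad\mbox{\it but}\qquad
T\not\lesssim Z_1\oplus2Z_2\oplus\cdots\oplus lZ_l.\leqno(6.3)
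$$

\nt
{\bf Proof.} Let $G$ be the free abelian group on $u,g_1,g_2,\dots$, with
positive cone generated by all the elements $g_n$, $\,u-g_n$ and
$(n+1)g_n-u$. The homomorphism $u\mapsto1$, $g_n\mapsto2/3$ is strictly
positive on these generators, so $G$ is partially ordered. Clearly, $u$ is an
order-unit. Suppose that
$$
\sum_{n\le l}ng_n-u=
\sum_n\bigl(a_ng_n+b_n(u-g_n)+c_n((n+1)g_n-u)\bigr)
$$
with integers $a_n,b_n,c_n\ge0$. The coefficients of $u$ show that
$c_n\ge b_n+1$ for some $n$. Then the coefficient of $g_n$ is at least $n+1$
on the right and at most $n$ on the left. This contradiction shows that
$u\not\le\sum_{n\le l}ng_n$.

\mk
By Corollary 5.5 and cancellation, there is a unit-regular algebra $S$ with
idempotents $e_n$ such that $(1-e_n)S\lesssim n(e_nS)$ for all $n$, while
$S\not\lesssim\bigoplus_{n\le l}n(e_nS)$ for all $l$. The former relations
involve only countably many elements. Passing to a unit-regular subalgebra
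containing these, we may assume that $S$ has countable dimension.

\mk
Write $S=T/J$ as in Lemma 6.1, and lift $e_n$ to an idempotent $f_n\in T$.
The lifting facts give $(1-f_n)T=P_n\oplus K_n$ with $P_n\lesssim n(f_nT)$ and
$K_n=K_nJ$. Put $Z_n=f_nT\oplus K_n$. Then $T=Z_n\oplus P_n\lesssim(n+1)Z_n$.
Since $Z_n/Z_nJ\cong e_nS$, the second part of (6.3) follows by reduction
modulo $J$.\qed

\bs
The direct limit below follows the pattern of the point-evaluation
constructions of simple $C^*$-algebras by Goodearl [Go$_3$] and Villadsen
[Vi].

\bs\nt
{\bf Proof of Theorem 1.3.} Take $T$ and $Z_n$ as in Proposition 6.2, and let
${\mathcal P}$ be the category of finitely generated projective $T$-modules.
Each coordinate projection $T\to\M_d(k)$ gives a $k$-linear functor
$X\mapsto X\otimes_Tk^d$ from ${\mathcal P}$ to finite-dimensional spaces. No
nonzero morphism is killed by all of these functors. List them as
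$\omega_1,\omega_2,\dots$, with each one repeated infinitely often.

\mk
Put $P_0=T$ and $Q_0=\bigoplus_{n\le2N}nZ_n$. Given $P_{i-1}$ and $Q_{i-1}$,
let $X_{i-1}=P_{i-1}\oplus Q_{i-1}$, and choose $c_i$ with
$X_{i-1}\lesssim c_iT$. Choose a finite set $I_i$ of integers, all larger
than $2N$, than $\dim_k\omega_i(Q_{i-1})$, and than every member of
$I_1,\dots,I_{i-1}$, such that
$$
\sum_{n\in I_i}\frac1{n+1}\ge i\,c_i.\leqno(6.4)
$$
Let $Y_i=\bigoplus_{n\in I_i}Z_n$, define a $k$-linear functor on
${\mathcal P}$ by
$$
\Theta_i(X)=X\oplus(\omega_i(X)\otimes_kY_i),
$$
and put $P_i=\Theta_i(P_{i-1})$, $\,Q_i=\Theta_i(Q_{i-1})$. The algebras
$S_i={\rm End}_T(X_i)$ are unit-regular, and $\Theta_i$ gives a unital
embedding $S_{i-1}\to S_i$. Their direct limit $S$ is unit-regular. Let
$e\in S$ be the idempotent which at each stage is the projection onto $P_i$
along $Q_i$.

\mk
For $m=(2N+1)!$ and $n\le2N$, the first part of (6.3) gives
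$(m/2)\,T\lesssim mn\,Z_n$. So $mN\,P_0\lesssim mQ_0$, and hence
$mN(eS)\lesssim m((1-e)S)$. If $eS\lesssim(1-e)S$, then $P_i\lesssim Q_i$ for
some $i$. But $T\lesssim P_i$, while the choice of $I_1,\dots,I_i$ ensures
that $Q_i\lesssim\bigoplus_{n\le l}nZ_n$ for large $l$. This contradicts
(6.3).

\mk
To see that $S$ is simple, let $0\ne a\in S_j$, and choose $i>j$ with
$\omega_i(a)\ne0$. The image $a'$ of $a$ in $S_{i-1}$ has $a$ as a diagonal
block, so $\omega_i(a')\ne0$. The image of $a$ in $S_i$ has the diagonal
block $\omega_i(a')\otimes1_{Y_i}$, through which the identity of $Y_i$
factors. Since $Y_i$ is a generator by (6.3), $a$ generates the unit ideal
of $S_i$.

\mk
Finally, a nonzero unit-regular ring has a real rank function
[Go$_1$:~(18.5)], and any such function $\rk$ is determined by its values on
idempotents. Since $X_i$ is a progenerator, the restriction of $\rk$ to $S_i$
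corresponds to an additive function $s\ge0$ on ${\mathcal P}$ with
$s(X_i)=1$. By (6.3) and (6.4),
$$
1\ge s(Y_i)\ge i\,c_i\,s(T)\ge i\,s(X_{i-1}).
$$
Let $h\in S_{i-1}$ be an idempotent with image $X$, and put
$\lambda=\dim_k\omega_i(X)/\dim_k\omega_i(X_{i-1})$. Then
$$
\rk(h)=s(\Theta_i(X))=s(X)+\lambda\,(1-s(X_{i-1})).
$$
This differs by at most $1/i$ from $\lambda$, which does not depend on $\rk$.
As $i$ can be taken arbitrarily large, $\rk$ is unique.\qed

\bs\nt
{\bf \S7. \ Open Questions}

\bs
For a group that is not totally ordered, Theorem 5.3 gives only an embedding
into $K_0(S)$. Some enlargement is unavoidable in general, since $K_0$ of a
unit-regular ring has the Riesz interpolation property. Thus the following
case of the realization problem for regular rings (see [Ar]) is not decided
here.

\bs\nt
{\bf Question 7.1.} {\it Is every countable interpolation group with
order-unit isomorphic to $(K_0(S),[S])$ for some unit-regular ring $S$}?

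\bs
The proof of Theorem 4.1 subtracts ranks, so our method controls only stable
isomorphism classes of projective modules. In particular, it does not settle
the well known separativity problem for regular rings (again see [Ar]). We
ask for a version of it that needs no cancellation.

\bs\nt
{\bf Question 7.2.} {\it Which rank functions with values in a partially
ordered commutative monoid are induced by a homomorphism to a regular ring
$S$, together with an order-embedding of that monoid into the monoid of
isomorphism classes of finitely generated projective $S$-modules}?

\end{document}
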